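\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{res}{Result}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\n{\mathfrak n}
\def\fu{\mathfrak u}
\def\ff{\mathfrak f}
\def\fr{\mathfrak r}
\def\cS{\mathcal S}
\def\cP{\mathcal P}
\def\ep{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\diag}{diag}

\title{On the Rational Homotopy Lie Algebra of $E_{10}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the minimal generators and relations of the Samelson Lie algebra of the Kac--Moody group $E_{10}$. The generators of degree $2k$ are the cusp forms of weight $k+5$ for $SL_2(\Z)$. The relations of degree $2k$ are the Siegel cusp forms of weight $\Sym^k\otimes\det^5$ for $Sp_4(\Z)$, and the quadratic part of a relation is the restriction of the form to the diagonal. The even part of the Lie algebra has cohomological dimension seven. Generators and relations are both detected by residual Eisenstein cohomology classes of the Weyl group.
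\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns the Samelson product on the rational homotopy groups of the unitary form $K$ of the Kac--Moody group $E_{10}$. By the theorem of Milnor and Moore, to know this product is to know the Pontryagin ring $H_*(K;\Q)$.

The ranks of the homotopy groups of an indefinite Kac--Moody group can be read off from the growth series of its Weyl group, see \cite{kac,ZJ}. For $E_{10}$ there is a single odd class, of degree $3$, and an infinite dimensional even part
$$\n=\bigoplus_{k\geq 1}\n_k,\qquad \n_k=\pi_{2k}(K)\otimes\C .$$
The problem is to find the structure of the Lie algebra $\n$. The ranks give only the Euler characteristic of $H_*(\n)$, whereas generators and relations are measured by $H_1(\n)$ and $H_2(\n)$ separately.

We identify $H^*(\n)$ with the cohomology of the Weyl group $W$ with coefficients in the functions on the light cone. Now $W$ is an arithmetic subgroup of $O(9,1)$ with one cusp. The Kostant representatives show that a class of degree $n=1,2$ comes from cusp forms and from poles of Eisenstein series at $s=4-n$. We prove that the cusp forms contribute nothing and that the poles are counted by theta series of the lattice $E_8$. This leads to the following answer (Theorems \ref{main1} and \ref{main2}).

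\begin{res}
For every $k\geq1$ the following holds.
\begin{enumerate}
\item The space of minimal generators of $\n$ in degree $2k$ is isomorphic to $S_{k+5}(SL_2(\Z))$.
\item The space of minimal relations in degree $2k$ is isomorphic to the space of Siegel cusp forms of weight $\Sym^k\otimes\det^5$ for $Sp_4(\Z)$. Up to brackets of length at least four, the relation belonging to a form $F$ is the restriction of $F$ to diagonal period matrices, read as a sum of brackets of two elliptic cusp forms. This quadratic part is non-zero whenever $F\neq0$.
\end{enumerate}
Moreover, $\n$ has cohomological dimension $7$.
\end{res}

Thus the first generator, in degree $14$, is Ramanujan's $\Delta$. The first relation, in degree $36$, says that it commutes with the generator $E_4\Delta$ of degree $22$.

Section 1 passes from $\n$ to $W$.

Section 2 gives the Kostant data at the cusp and reduces the problem to square-integrable automorphic forms.

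Section 3 uses the special cycles of Funke and Millson to map the homology of $W$ onto spaces of cusp forms.

Section 4 bounds the poles of the Eisenstein series, and section 5 disposes of the cuspidal cohomology.

Section 6 contains the main theorems, a consequence for the classifying space $BK$, and a remark on what is left open.

\medskip
The closest earlier work is that of Zhao and Gao \cite{ZG}. They treat the generic Kac--Moody groups, those with $a_{ij}a_{ji}\geq4$ for all $i\neq j$, for which $\n$ is free. Zhao, Gao and Ruan \cite{ZGR} express the groups $H^*(BK;\Q)$ in general through the invariants of the finite parabolic subgroups of $W$, and find the ring structure in special cases. Ruan and Zhao \cite{RZ} study rank three. We know of no earlier determination of the generators or relations for $E_{10}$. On the automorphic side we rely on Funke--Millson \cite{FM}, on M{\oe}glin \cite{moe} and on Bergeron--Millson--M{\oe}glin \cite{BMM}. The last work rests on Arthur's classification, and our main theorems share this dependence. The treatment of residual classes as theta lifts follows the strategy of \cite{BLMM}, where it is written out for trivial coefficients.

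\subsection*{Notation and Conventions}
Homology and cohomology have complex coefficients unless a module is indicated. Duals of graded spaces, written $(\cdot)^\vee$, are graded duals. The part of $H^i(\n)$ of topological degree $2k$ is $H^i(\n)_k$, and similarly in homology.

The root lattice of $E_{10}$ is the even unimodular lattice
$$L=E_8\oplus U,\qquad U=\Z\delta\oplus\Z\delta',\quad(\delta,\delta)=(\delta',\delta')=0,\quad(\delta,\delta')=1,$$
of signature $(9,1)$. It is also the character lattice of the maximal torus $T\subset K$. Put $V=L\otimes\Q$ and $V_0=E_8\otimes\Q$. The Weyl group $W$ consists of all isometries of $L$ which preserve each half of the light cone \cite[Ch.~27]{CS}. We write $\Gamma=W\cap SO(V)$, $W_0=O(E_8)$ and $\Gamma_0=SO(E_8)$. The space $D$ of negative lines in $V_\R$ is hyperbolic $9$-space.

Let $q\in\Sym^2V_\C$ be the invariant quadratic element, and put
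$$R=\bigoplus_{k\ge0}R_k=\Sym(V_\C)/(q).$$
The $SO(V)$-module $R_k$ is self-dual and irreducible, of highest weight $(k,0,0,0,0)$. By Borel's density theorem it is irreducible under $\Gamma$.

The letter $n$ always stands for $1$ or $2$. For a tuple $x=(x_1,\dots,x_n)$ of vectors and $u\in\C^n$ we put $xu=\sum u_jx_j$, and $(x,x)$ is the Gram matrix. A tuple in a lattice is \emph{primitive} if it is a basis of a direct summand. We let $\cS^{(n)}_k$ be the space of cusp forms of weight $\Sym^k\otimes\det^5$ for $Sp_{2n}(\Z)$. Its elements are functions $F(\tau;u)$ which are homogeneous polynomials of degree $k$ in $u$. In particular $\cS_k^{(1)}=S_{k+5}(SL_2(\Z))$. Finally, $[H]=H(\Q)\backslash H(\A)$ for an algebraic group $H$ over $\Q$.

\section{Generalities on the flag variety and the Weyl group}

\subsection{}
We first recall some facts on $\Lambda=H^*(K/T)$ from \cite[Ch.~XI]{kumar}. It has the Schubert basis $\ep^w$, $w\in W$, with $\ep^w$ of degree $2l(w)$. The group $W$ acts on $\Lambda$ through its right action on $K/T$. There are Demazure operators $\partial_i$, which send $\ep^w$ to $\ep^{ws_i}$ if $l(ws_i)<l(w)$ and to $0$ otherwise. They satisfy
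$$s_i=1-\alpha_i\partial_i,\qquad \partial_is_i=-\partial_i,\qquad \partial_i(ab)=\partial_i(a)\,b+s_i(a)\,\partial_i(b).$$
In particular, the invariants of $s_i$ form the kernel of $\partial_i$. The characteristic homomorphism $\Sym(V_\C)\to\Lambda$ commutes with the $\partial_i$ and is bijective in topological degree two.

The next lemma is due to Kac \cite{kac}. We include the short proof.

\begin{lem}\label{free}
The characteristic homomorphism embeds $R$ in $\Lambda$, and $\Lambda$ is a free $R$-module.
\end{lem}
\begin{proof}
The image of $q$ is killed by all $\partial_i$, so it is zero. Let $\lambda$ be a regular dominant weight. The coefficients in Chevalley's formula are positive and $W$ is infinite, so $\lambda^k$ has non-zero image. As $R_k$ is irreducible, it injects.

Put $\Lambda_{(d)}=R\cdot\Lambda^{\leq2d}$ and $Q^d=\Lambda^{2d}/(\Lambda^{2d}\cap\Lambda_{(d-1)})$. The $\Lambda_{(d)}$ are stable under the $\partial_i$. The surjection $R\otimes Q^d\to\Lambda_{(d)}/\Lambda_{(d-1)}$ intertwines $\partial_i\otimes1$ with $\partial_i$. A non-zero element of lowest degree in its kernel would be killed by all $\partial_i\otimes 1$, and so would lie in $R^W\otimes Q^d=1\otimes Q^d$. The map is injective there, so the kernel is zero.
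\end{proof}

\subsection{}
The left action of $K$ on $K/T$ makes $\n\subset H_*(K)$ act on $\Lambda$ by derivations. This action commutes with $W$. We show that $\Lambda$ is acyclic for both actions.

\begin{lem}\label{acn}
We have $H^0(\n;\Lambda)=R$ and $H^i(\n;\Lambda)=0$ for $i>0$.
\end{lem}
\begin{proof}
Put $Q=\Lambda\otimes_R\C$. The $E_3$-page of the spectral sequence of the torus bundle $K\to K/T$ is $\mathrm{Tor}^{\Sym(V_\C)}(\Lambda,\C)$. By Lemma \ref{free} it is $Q\oplus x_3Q$, with $x_3$ of total degree $3$, and it occupies rows $0$ and $1$ only. Hence $H^{\rm even}(K)=Q$ and $H^{\rm odd}(K)=x_3Q$.

By \cite{MM}, $H_*(K)$ is the enveloping algebra of $\pi_*(K)\otimes\C$. It follows that the odd homotopy has rank one and that $H_{\rm even}(K)=U(\n)$. Therefore $U(\n)\to H_*(K/T)$ is injective. Since $H_*(K/T)$ is a connected module coalgebra over $U(\n)$, it is a free module \cite[Thm.~4.4]{MM}. This gives the vanishing for $i>0$.

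It also shows that the Poincar\'e series of $\Lambda^\n$ is that of $\Lambda$ divided by that of $Q$. By Lemma \ref{free} this is the Poincar\'e series of $R$. Finally $Q^1=0$, so $\n_1=0$. Thus $\n$ kills $\Lambda^2$ for reasons of degree, and $R\subseteq\Lambda^\n$.
\end{proof}

Let $\mathcal F$ be the poset of those sets $I$ of simple reflections which generate a finite group $W_I$. The Davis complex of $W$ is contractible, and the realization $|\mathcal F|$ is a strict fundamental domain. The simplex $I_0\subset\dots\subset I_p$ has stabilizer $W_{I_0}$, see \cite{davis}. Thus, for a complex $W$-module $M$, the groups $H^*(W;M)$ are computed by the complex
\begin{equation}\label{davis}
C^p(M)=\bigoplus_{I_0\subset\dots\subset I_p}M^{W_{I_0}}.
\end{equation}

\begin{lem}\label{acw}
We have $H^0(W;\Lambda)=\C$ and $H^i(W;\Lambda)=0$ for $i>0$.
\end{lem}
\begin{proof}
Let $J(w)=\{s:l(ws)<l(w)\}$, which belongs to $\mathcal F$. The space $\Lambda^{W_I}$ has as basis the $\ep^w$ with $I\cap J(w)=\emptyset$. So $C^*(\Lambda)$ is the sum over $w$ of the cochain complexes of the pairs $(|\mathcal F|,|\mathcal F_w|)$, where $\mathcal F_w=\{I: I\cap J(w)\neq\emptyset\}$. The poset $\mathcal F$ has a least element, and $\mathcal F_1$ is empty. For $w\neq1$ the inclusions $I\supseteq I\cap J(w)\subseteq J(w)$ contract $\mathcal F_w$.
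\end{proof}

\begin{prop}\label{compare}
There are isomorphisms $H^i(\n)_k\cong H^i(W;R_k)$ which respect cup products.
\end{prop}
\begin{proof}
Consider the inclusions of differential graded algebras
$$C^*(W;R)\longrightarrow C^*\bigl(W;\textstyle\bigwedge^*\n^\vee\otimes\Lambda\bigr)\longleftarrow\textstyle\bigwedge^*\n^\vee .$$
Here $C^*(W;\cdot)$ denotes group cochains, and $\bigwedge^*\n^\vee\otimes\Lambda$ carries the Chevalley--Eilenberg differential. This last complex is finite dimensional in each topological degree. The first arrow is a quasi-isomorphism by Lemma \ref{acn}, the second by Lemma \ref{acw}.
\end{proof}

In sections 2 to 5 we assume $k\geq1$.

\section{The group $SO(9,1)$ and its parabolic subgroup}

\subsection{}
The lattices $L$ and $E_8$ are alone in their genera and admit reflections. Hence $\Gamma\backslash SO(V_\R)^\circ$ and $\Gamma_0\backslash SO(8)$ are the adelic quotients of level one for $SO(V)$ and $SO(V_0)$. The same is true of $W$ and $W_0$ for the full orthogonal groups.

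The quotient $\Gamma\backslash D$ has one cusp, the line spanned by $\delta$. The corresponding parabolic subgroup has Levi factor $GL_1\times SO(V_0)$. Its unipotent radical consists of the maps $\nu(b)$, $b\in V_0$, given by
$$\nu(b)\delta=\delta,\qquad \nu(b)y=y-(y,b)\delta\quad(y\in V_0),\qquad \nu(b)\delta'=\delta'+b-\tfrac12(b,b)\delta .$$
We identify its complex Lie algebra $\fu$ with $V_{0,\C}$. The stabilizer of $\delta$ in $W$ is $W_\delta=\nu(E_8)\rtimes W_0$. By van Est's theorem, $H^*(W_\delta;M)=H^*(\fu;M)^{W_0}$ for every algebraic $O(V)$-module $M$.

\begin{lem}\label{orbit}
The primitive tuples in $L^n$ with a given positive definite even Gram matrix form one $\Gamma$-orbit.
\end{lem}
\begin{proof}
By Nikulin \cite[Thms.~1.12.4 and 1.14.4]{nik}, a positive definite even lattice of rank at most two embeds primitively in $E_8$, and any two primitive embeddings in $L$ differ by an element of $O(L)$. The stabilizer of a tuple in $E_8$ contains $O(U)$, which maps onto $O(L)/\Gamma\cong(\Z/2)^2$.
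\end{proof}

\subsection{Kostant data}\label{kostant}
For the highest weight $\lambda$ of $R_k$ we have $\lambda+\rho=(k+4,3,2,1,0)$. A Kostant representative $w$ brings one entry to the front, possibly with a change of sign. Write $-s_w$ for the resulting first entry. By Kostant's theorem, $w$ contributes to $H^{l(w)}(\fu;R_k)$ the irreducible $SO(8)$-module with the following highest weight:
$$\begin{array}{c|c|c}
l(w)&\text{highest weight}&s_w\\ \hline
0,\ 8&(0,0,0,0)&-(k+4),\ k+4\\
1,\ 7&\mu_1=(k+1,0,0,0)&-3,\ 3\\
2,\ 6&\mu_2=(k+1,1,0,0)&-2,\ 2\\
3,\ 5&\mu_3=(k+1,1,1,0)&-1,\ 1\\
4,\ 4&(k+1,1,1,\pm1)&0,\ 0
\end{array}$$

We shall use a concrete model for the weight $\mu_n$. If $\xi_1,\dots,\xi_n$ span a totally isotropic subspace of $V_{0,\C}$, put
$$P_\xi(y;u)=\det\bigl((y_i,\xi_j)\bigr)\,(yu,\xi_1)^k,\qquad y\in V_{0,\C}^n .$$
These polynomials are pluriharmonic in $y$. They span an $O(8)$-module $\cP_n$ which is irreducible under $SO(8)$, of highest weight $\mu_n$. Every $P\in\cP_n$ satisfies
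\begin{equation}\label{equiv}
P(ya;u)=\det(a)\,P(y;au),\qquad a\in GL_n(\C).
\end{equation}

\subsection{}
Let $P\in\cP_n^{\Gamma_0}$ and $v\in\cP_n^\vee$. Then $\phi_{P,v}(g)=v(g^{-1}P)$ is a function on $\Gamma_0\backslash SO(8)$, and so an automorphic form of level one on $SO(V_0)$. Let $I(\mu_n,s)$ be the principal series of $SO(V_\R)^\circ$, in the unitary normalization. Forming Eisenstein series gives a meromorphic family $E(P,s)$ of intertwining maps from $I(\mu_n,s)$ to automorphic forms for $\Gamma$. It is linear in $P$ and converges for $\mathrm{Re}(s)>4$. We denote by $m_n$ the rank of the map
$$P\longmapsto\mathrm{Res}_{s=4-n}E(P,s).$$

\begin{prop}\label{L2}
$\dim H^n(\Gamma;R_k)\leq\dim H^n_{\rm cusp}(\Gamma;R_k)+m_n$.
\end{prop}
\begin{proof}
This is an instance of Harder's theory in rank one \cite{harder}. We argue with Franke's theorems \cite[Thms.~14 and 18]{franke}. The cohomology of $\Gamma$ is the relative Lie algebra cohomology of the automorphic forms having the generalized infinitesimal character of $R_k$. The quotient of this space by its square-integrable part is built from direct summands of induced modules with parameter $s=s_w\geq0$. Since $SO(V_{0,\R})$ is compact, such a module has cohomology only in degree $l(w)$. The table shows that $l(w)\geq4$. So every class of degree $n$ comes from the discrete spectrum.

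By the same table, a residual constituent with this infinitesimal character is the Langlands quotient of $I(\mu_j,4-j)$ for some $j\in\{1,2,3\}$. Indeed, the remaining point $k+4$ lies in the domain of convergence. The cohomology of this quotient with coefficients in $R_k$ is one-dimensional in the degrees $j$ and $9-j$, and zero elsewhere \cite[VI.4]{BW}. Only $j=n$ contributes, and the multiplicity is $m_n$.
\end{proof}

\section{Special cycles and theta series}

\subsection{}
Let $x\in V^n$ have positive definite Gram matrix. The lines orthogonal to $x$ form a totally geodesic subspace $D_x\subset D$ of codimension $n$, which is co-oriented by $x$. For a positive definite half-integral matrix $\beta$ put
$$Z_\beta(u)=\frac1{k!}\sum_{x\in L^n,\ (x,x)=2\beta}D_x\otimes(xu)^k .$$
This is a locally finite, $W$-invariant, co-oriented cycle. It therefore has a class in $H^n(W;R_k)$.

Let $\varphi$ be the Kudla--Millson Schwartz form on $V_\R$, which takes values in $1$-forms on $D$. Funke and Millson \cite[\S5]{FM} use the Schwartz forms
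$$\varphi_{n,k}(x;u)=\frac1{k!}\,(u_1\mathcal D_1+\dots+u_n\mathcal D_n)^k\ \varphi(x_1)\wedge\dots\wedge\varphi(x_n).$$
Here $\mathcal D_j$ is one fixed first order operator with coefficients in $V_\R$, applied in the variable $x_j$. We project the values to $R_k$. Let $\theta_{n,k}(\tau;u)$ be the theta kernel attached to $\varphi_{n,k}$ and $L^n$. It is a closed $R_k$-valued $n$-form on $D$. The definition gives at once
\begin{equation}\label{product}
\theta_{2,k}\bigl(\diag(\tau_1,\tau_2);u\bigr)=\sum_{a+b=k}\theta_{1,a}(\tau_1;u_1)\wedge\theta_{1,b}(\tau_2;u_2).
\end{equation}

\begin{thm}[{\cite[Thm.~1.1]{FM}}]\label{FM}
The cohomology class of $\theta_{n,k}$ is a holomorphic cusp form of weight $\Sym^k\otimes\det^5$, and
$$[\theta_{n,k}(\tau;u)]=\sum_{\beta>0}[Z_\beta(u)]\,e^{2\pi i\tr(\beta\tau)} .$$
\end{thm}

The theorem is stated for torsion-free congruence subgroups, and we obtain it for $W$ by taking invariants. As $L$ is even unimodular, the kernel is modular for the full group $Sp_{2n}(\Z)$. Pairing with the kernel thus defines a map
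$$\Theta_n:H^n(W;R_k)^\vee\longrightarrow\cS^{(n)}_k .$$

\subsection{}
For $P\in\cP_n$ we have the classical theta series
$$\vartheta(P)(\tau;u)=\sum_{y\in E_8^n}P(y;u)\,e^{\pi i\tr((y,y)\tau)}\ \in\cS_k^{(n)} .$$
Funke and Millson showed in general that their kernel restricts to theta series on the boundary \cite{FM2}. In our case this can be seen directly.

\begin{prop}\label{boundary}
For each $P\in\cP_n$ there is a linear form on $H^n(W_\delta;R_k)$ whose value on the restriction of $[\theta_{n,k}]$ is $\vartheta(P)$.
\end{prop}
\begin{proof}
Parametrize $D$ by the vectors $z=\nu(b)(\delta'-t\delta)$, with $b\in V_{0,\R}$ and $t>0$. For $x_j=y_j+c_j\delta+a_j\delta'$ we have
$$(x_j,z)=(y_j,b)+c_j-a_j\bigl(t+\tfrac12(b,b)\bigr).$$
If $a_j\neq0$, this can vanish only for $t\leq(x_j,x_j)/2a_j^2$.

Fix $\beta$ and restrict $Z_\beta$ to a horosphere on which $t$ is large. Only tuples with all $a_j=0$ remain, and for these $(y,y)=2\beta$. The equations of $D_x$ become $(y_j,b)+c_j=0$, and on this locus $x_j=\nu(b)y_j$. Averaging the resulting current over the torus $V_{0,\R}/E_8$ does not change its class. The averaging replaces the sum of delta functions over $c\in\Z^n$ by its mean value, which is $1$. So the restriction of $[Z_\beta(u)]$ is represented by the Lie algebra cocycle
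$$\frac1{k!}\sum_{y\in E_8^n,\ (y,y)=2\beta}(y_1,\cdot)\wedge\dots\wedge(y_n,\cdot)\otimes(yu)^k\ \in\textstyle\bigwedge^n\fu^\vee\otimes R_k .$$

Take $\xi$ as in section \ref{kostant}. Evaluation at the isotropic vector $\xi_1$ is a linear form $e$ on $R_k$. It is annihilated by each $\xi_j\in\fu$, because $(\xi_1,\xi_j)=0$. Therefore $k!\,\xi_1\wedge\dots\wedge\xi_n\otimes e$ is a Lie algebra cycle. Its value on the above cocycle is the $\beta$-th coefficient of $\vartheta(P_\xi)$. The $P_\xi$ span $\cP_n$, so the proposition follows.
\end{proof}

\subsection{The basis problem}\label{basisproblem}
The Satake parameters of an eigenform in $\cS_k^{(n)}$ have absolute value one. For $n=1$ this is Deligne's theorem. For $n=2$ it is Weissauer's \cite{weiss}: the only exceptions at level one are the Saito--Kurokawa lifts, which are scalar valued and so are excluded by $k\geq1$. See also \cite[\S9.1]{CL}.

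The next statement is a vector valued case of B\"ocherer's criterion \cite{boe}. We derive it from the Rallis inner product formula.

\begin{prop}\label{basis}
The map $\vartheta:\cP_n\to\cS_k^{(n)}$ is surjective. Consequently $\Theta_n$ is surjective.
\end{prop}
\begin{proof}
Choose an orthogonal basis of eigenforms $F_i$. They generate mutually orthogonal irreducible cuspidal representations $\sigma_i$ of $Sp_{2n}(\A)$. All of these have the same archimedean component $\sigma_\infty$, the lowest weight module of weight $\Sym^k\otimes\det^5$. It belongs to the discrete series, since $5>n$.

Fix $P\in\cP_n$ and $u$ such that $\phi_\infty(y)=P(y;u)e^{-\pi\tr(y,y)}$ is non-zero. By Kashiwara and Vergne \cite{KV}, $\phi_\infty$ lies in the lowest $U(n)$-type of a copy of $\sigma_\infty$ inside the Weil representation $\omega$ for $V_{0,\R}$. Let $f_i\in\sigma_i$ be the component of $F_i$ which corresponds to this vector. Let $\phi$ be the product of $\phi_\infty$ with the characteristic function of $(E_8\otimes\widehat\Z)^n$, and let $\theta(\phi,f_i)$ be the theta lift to $O(V_0)$.

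Since $V_0$ is anisotropic, the Siegel--Weil formula of \cite{KR} applies. Together with the doubling method (see \cite[\S2]{li}) it shows that the $\theta(\phi,f_i)$ are mutually orthogonal, and that
$$\|\theta(\phi,f_i)\|^2=c\,\frac{L(4-n,\sigma_i,\mathrm{St})}{\zeta(4)\prod_{j=1}^n\zeta(8-2j)}\int_{Sp_{2n}(\R)}\langle\omega(g)\phi_\infty,\phi_\infty\rangle\,\overline{\langle\sigma_i(g)f_i,f_i\rangle}\,dg$$
with $c>0$. The integral is positive by Schur orthogonality. The Euler product converges absolutely at $4-n\geq2$, so the $L$-value is non-zero. Hence the $\theta(\phi,f_i)$ are linearly independent.

These lifts are functions on $W_0\backslash O(8)$. Up to a fixed constant, the value of $\theta(\phi,f_i)$ at $h\in O(8)$ is the Petersson product of $\vartheta(hP)$ with $F_i$. So no non-zero cusp form is orthogonal to the image of $\vartheta$. The second assertion follows from Proposition \ref{boundary}.
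\end{proof}

\section{Poles of Eisenstein series}

\subsection{}
A \emph{sign character} of $O(V_0)(\A)$ is an automorphic character which is trivial on $SO(V_0)(\A)$. We need the following theorem, which we state for our spaces.

\begin{thm}[\cite{moe}, see also \cite{GJS}]\label{poles}
Let $\sigma$ be an irreducible automorphic representation of $O(V_0)(\A)$. Suppose that an Eisenstein series on $O(V)$ induced from $|\cdot|^s\otimes\sigma$ has a pole at $s=4-n$. Then there is a sign character $\epsilon$ such that the theta lift of $\sigma\otimes\epsilon$ to $Sp_{2n}(\A)$ is non-zero.
\end{thm}

The theorem allows theta series of any level. The next lemma shows that level one suffices for us. For $x\in V_0^n$ let $H_x\subset SO(V_0)$ be the stabilizer of $x$.

\begin{lem}\label{periods}
Let $P\in\cP_n^{\Gamma_0}$ satisfy $\vartheta(P)=0$. Then
$$\int_{[H_x]}\phi_{P,v}(hg)\,dh=0$$
for all $x\in V_0^n$, $v\in\cP_n^\vee$ and $g\in SO(V_0)(\A)$.
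\end{lem}
\begin{proof}
Let $\Omega_\beta$ be the set of primitive $y\in E_8^n$ with $(y,y)=2\beta$. Using \eqref{equiv} and induction on $\det\beta$, we deduce from $\vartheta(P)=0$ that
\begin{equation}\label{prim}
\sum_{y\in\Omega_\beta}P(y;u)=0\qquad\text{for all }\beta>0 .
\end{equation}

Because the class number is one, we can arrange $g=1$ by changing $x$ and $v$. By averaging we may take $v$ to be invariant under $H_x(\R)$. If $x$ spans a space of dimension $r$, these invariants have the dimension of the $GL_r$-module with Young diagram $\mu_n$, see \cite{gelbart}. For $r<n$ there are none. For $r=n$ we may assume that $x$ is primitive, say $x\in\Omega_\beta$. The invariants then have dimension $\dim\Sym^k\C^n$, so they are spanned by the evaluations $P'\mapsto P'(x;u)$. We take $v$ to be such an evaluation.

Any two elements of $\Omega_\beta$ are conjugate under $SO(V_0)(\Q)$. For every prime $p$ they are also conjugate under $O(E_8\otimes\Z_p)$, by Witt's theorem for regular quadratic modules over local rings \cite[\S4]{kneser}. The reduction of $x^\perp$ modulo $p$ has dimension at least six, so it is not totally singular. Hence some reflection of $E_8\otimes\Z_p$ fixes $x$, and the elements of $\Omega_\beta$ are even conjugate under $SO(E_8\otimes\Z_p)$.

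It follows that the $\Gamma_0$-orbits in $\Omega_\beta$ correspond bijectively to the double cosets
$$H_x(\Q)\backslash H_x(\A_f)/\bigl(H_x(\A_f)\cap SO(E_8\otimes\widehat\Z)\bigr).$$
The coset belonging to $y$ has volume proportional to $|\Gamma_{0,y}|^{-1}$, and the integrand equals $P(y;u)$ on it. So the integral is a multiple of the sum \eqref{prim}.
\end{proof}

\begin{prop}\label{residual}
$m_n\leq\dim\cS_k^{(n)}$.
\end{prop}
\begin{proof}
It suffices to show that $E(P,s)$ is holomorphic at $4-n$ whenever $P\in\cP_n^{\Gamma_0}$ and $\vartheta(P)=0$. The kernel of $\vartheta$ is stable under $W_0$. So we may assume that $W_0$ acts on $P$ by $\det^e$, with $e\in\{0,1\}$.

The functions $\det(g)^e\,v(g^{-1}P)$ on $W_0\backslash O(8)$ extend the $\phi_{P,v}$ to automorphic forms on $O(V_0)$. They generate a finite sum of irreducible representations $\sigma$. By Lemma \ref{periods}, every vector of such a $\sigma$ has period zero over every $[H_x]$. Hence, for any sign character $\epsilon$, every vector of $\sigma\otimes\epsilon$ has period zero over the full stabilizer of $x$ in $O(V_0)$.

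Each Fourier coefficient of a theta lift to $Sp_{2n}$ along the Siegel parabolic unfolds to an integral of such periods. So the lift of $\sigma\otimes\epsilon$ vanishes. By Theorem \ref{poles}, the Eisenstein series of $\sigma$ are holomorphic at $4-n$. Their restrictions to $SO(V)$ include the series $E(P,s)$.
\end{proof}

\section{Cuspidal and residual cohomology}

\subsection{}
We need two more theorems. The first is the case $p=9$, $q=1$ of a result which holds for $SO(p,q)$ whenever $p>2n$ and $p+q-1>3n$. This condition is the reason for our restriction to $n\leq2$.

\begin{thm}[{\cite[Thm.~1.14]{BMM}}]\label{BMM}
Let $\Gamma'\subset\Gamma$ be a torsion-free principal congruence subgroup. Then $H^n_{\rm cusp}(\Gamma';R_k)$ is spanned by the cuspidal projections of the classes of the cycles $(\Gamma'_x\backslash D_x)\otimes(xu)^k$, where $x\in V^n$ has positive definite Gram matrix and $u\in\C^n$.
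\end{thm}

\begin{thm}[\cite{rallis,moe}]\label{back}
Let $\pi$ be an irreducible cuspidal representation of $O(V)(\A)$, and let $j$ be minimal such that its theta lift $\sigma$ to $Sp_{2j}(\A)$ is non-zero. Then $\sigma$ is irreducible and cuspidal, and its lift back to $O(V)(\A)$, by the conjugate kernel, is $\pi$.
\end{thm}

\begin{prop}\label{cusp}
$H^n_{\rm cusp}(\Gamma;R_k)=0$.
\end{prop}
\begin{proof}
Suppose not. By duality there is a non-zero $\Gamma$-invariant cuspidal harmonic form $\eta$ of degree $9-n$ with values in $R_k$. We may assume that $W$ acts on $\eta$ by a character, and that the coefficients of $\eta$ lie in one irreducible cuspidal representation $\pi$ of $O(V)(\A)$. Since $\eta$ decreases rapidly, it defines a class with compact support. By Theorem \ref{FM},
$$F=\int_{\Gamma\backslash D}\theta_{n,k}\wedge\eta\ \in\cS_k^{(n)} .$$

We claim that $F\neq0$. The pairing of a class with $\eta$ depends only on its cuspidal projection. So, by Theorem \ref{BMM}, the period of $\eta$ over $(\Gamma_x\backslash D_x)\otimes(xu)^k$ is a non-zero polynomial in $u$ for some $x$. This property depends only on the rational span of $x$. Choose such an $x$ primitive in $L^n$ and with $\det(x,x)$ minimal, and put $2\beta=(x,x)$. By minimality, the imprimitive tuples in $Z_\beta$ contribute nothing to the $\beta$-th coefficient of $F$. By Lemma \ref{orbit}, the primitive ones form the orbit of $x$. So this coefficient is non-zero.

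In particular $\pi$ lifts to $Sp_{2n}$. This is its first occurrence. Indeed, if $\pi$ corresponds to a representation of $Sp_{2j}$, then at almost all $p$ the Satake parameter of $\pi$ is obtained from that of its partner by adjoining $p^{4-j},p^{3-j},\dots,p^{j-4}$, see \cite{rallis82}. Apply this with $j=n$ to an eigenform which is not orthogonal to $F$. By section \ref{basisproblem}, no Satake parameter of $\pi$ exceeds $p^{4-n}$ in absolute value. So $j<n$ is impossible.

Theorem \ref{back} now shows that the Petersson product of $\theta_{n,k}$ with $F$, taken in the variable $\tau$, is a closed form on $\Gamma\backslash D$ with cuspidal coefficients. Its constant term vanishes, so its class restricts to zero at the cusp. By Proposition \ref{boundary}, $F$ is orthogonal to every $\vartheta(P)$. Proposition \ref{basis} gives $F=0$, a contradiction.
\end{proof}

\subsection{}
We can now determine the cohomology of $W$ in degrees one and two.

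\begin{thm}\label{weyl}
Let $n\in\{1,2\}$ and $k\geq1$. Then $\Theta_n:H^n(W;R_k)^\vee\to\cS_k^{(n)}$ is an isomorphism, and $H^n(W;R_k\otimes\det)=0$. Every class in $H^n(W;R_k)$ is represented by a residue of Eisenstein series.
\end{thm}
\begin{proof}
We have $H^n(\Gamma;R_k)=H^n(W;R_k)\oplus H^n(W;R_k\otimes\det)$. Propositions \ref{basis}, \ref{L2}, \ref{cusp} and \ref{residual} give
$$\dim\cS_k^{(n)}\leq\dim H^n(W;R_k)\leq\dim H^n(\Gamma;R_k)\leq m_n\leq\dim\cS_k^{(n)} .$$
So equality holds throughout. The last assertion follows from Proposition \ref{cusp} and the proof of Proposition \ref{L2}.
\end{proof}

\section{The structure of the homotopy Lie algebra}

\subsection{Generators and relations}
Let $\ff$ be the free Lie algebra on $\bigoplus_kS_{k+5}(SL_2(\Z))$, where a form of weight $k+5$ has degree $2k$. For $F\in\cS^{(2)}_k$ write
$$F\bigl(\diag(\tau_1,\tau_2);u\bigr)=\sum_{a+b=k}F_{a,b}(\tau_1,\tau_2)\,u_1^au_2^b,\qquad F_{a,b}\in\cS_a^{(1)}\otimes\cS_b^{(1)},$$
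and let $\Wt(F)=\sum F_{a,b}$. This is the Witt operator. The power of the determinant in the weight is odd, so the tensor $\Wt(F)$ is antisymmetric. We regard it as an element of $\ff$ of bracket length two.

\begin{thm}\label{main1}
There is a minimal presentation $\n=\ff/\fr$, with $\fr/[\ff,\fr]\cong\bigoplus_k\cS_k^{(2)}$. The relation corresponding to $F\in\cS^{(2)}_k$ has degree $2k$ and is of the form
$$\Wt(F)+(\text{brackets of even length}\geq4).$$
The map $\Wt$ is injective.
\end{thm}
\begin{proof}
Proposition \ref{compare} and Theorem \ref{weyl} give $H_n(\n)_k\cong\cS_k^{(n)}$ for $n=1,2$. Since $\n$ is positively graded, a homogeneous lift of $H_1(\n)$ generates it minimally. By Hopf's formula, the kernel $\fr$ of $\ff\to\n$ satisfies $\fr/[\ff,\fr]=H_2(\n)$.

Up to a universal non-zero scalar, the map which sends a relation to its quadratic part is the transpose of the cup product $H^1(\n)\otimes H^1(\n)\to H^2(\n)$. By \eqref{product}, the isomorphisms $\Theta_1$ and $\Theta_2$ carry this transpose to $\Wt$. Furthermore, $\cS_k^{(1)}$ vanishes for even $k$ and $\cS_k^{(2)}$ vanishes for odd $k$. So only brackets of even length occur in a homogeneous minimal relation.

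Finally, suppose that $\Wt(F)=0$. The divisor of Igusa's form $\chi_{10}$ is twice the orbit of the diagonal \cite{vdG}. Hence $F^2/\chi_{10}$ is a holomorphic modular form of weight $\Sym^{2k}\otimes\det^0$. For $k\geq1$ such a form is zero by Freitag's vanishing theorem \cite{freitag}. So $F=0$.
\end{proof}

The first generators have the degrees $14,22,26,30,34,38,38$. As $\Wt$ is injective, there is no relation below degree $36$. The space $\cS^{(2)}_{18}$ is one-dimensional \cite{vdG}, which gives the relation $[\Delta,E_4\Delta]=0$. In particular $\n$ is not free.

The class of degree $3$ is central in $\pi_*(K)\otimes\C$, since $\n_3=0$ and there is no other odd homotopy. So the theorem also gives generators and relations for the Pontryagin ring, which is the tensor product of $U(\n)$ with an exterior algebra on that class.

\subsection{The cohomological dimension}

\begin{thm}\label{main2}
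We have $H^i(\n)=0$ for $i\geq8$, and
$$\sum_k\dim H^7(\n)_k\,t^k=\frac{t^{119}}{\prod_{d\in\{8,12,14,18,20,24,30\}}(1-t^d)} .$$
\end{thm}
\begin{proof}
By Proposition \ref{compare} we have to compute $H^i(W;R_k)$, and we may assume $k\geq1$. These groups vanish for $i\geq9$, because $W\backslash D$ is non-compact of dimension nine. The orientation character of $W$ is $\det$. So $H^{9-n}(W;R_k)$ is dual to $H^n_c(W\backslash D;R_k\otimes\det)$.

The groups $H^i(W;R_k\otimes\det)$ vanish for $i=0$ by irreducibility, and for $i=1,2$ by Theorem \ref{weyl}. The long exact sequence of the boundary therefore gives
$$H^n_c(W\backslash D;R_k\otimes\det)\cong\bigl(H^{n-1}(\fu;R_k)\otimes\det\bigr)^{W_0},\qquad n=1,2 .$$
The group $W_0$ acts trivially on $H^0(\fu;R_k)=\C\delta^k$, so $H^8(W;R_k)=0$.

By section \ref{kostant}, $H^1(\fu;R_k)$ is the Cartan component of $V_{0,\C}\otimes\Sym^kV_{0,\C}$. As an $O(8)$-module this is the space of harmonic polynomials of degree $k+1$. The anti-invariant polynomials of $W_0$ form a free module over the invariants, generated by the product of the $120$ positive roots. The basic invariants have the degrees $2,8,12,14,18,20,24,30$. Passing to harmonic polynomials removes the invariant of degree $2$, and the formula follows.
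\end{proof}

\subsection{The classifying space}

\begin{cor}
The Poincar\'e series of $BK$ is coefficientwise at least
$$\frac1{1-t^4}\Bigl(1+\sum_{k\geq1}\dim\cS^{(1)}_k\,t^{2k+1}+\sum_{k\geq1}\dim\cS_k^{(2)}\,t^{2k+2}\Bigr),$$
with equality through degree $64$.
\end{cor}
\begin{proof}
By Kitchloo \cite{kitch}, $BK$ is the homotopy colimit over $I\in\mathcal F$ of the classifying spaces of the compact subgroups $K_I\supseteq T$ with Weyl group $W_I$. The simplicial Chern--Weil map is a quasi-isomorphism from $\Sym(V_\C)^{W_I}$ to the de Rham complex of $BK_I$, and it is natural in $I$. So \eqref{davis}, with $M=\Sym(V_\C)\cong\C[q]\otimes R$, computes $H^*(BK)$; compare \cite{ZGR}. By Proposition \ref{compare},
$$H^m(BK)\cong\bigoplus_{i+2k+4j=m}H^i(\n)_k .$$
The terms with $i\leq2$ give the stated series. The three lowest elements of a homogeneous basis of $\n$ have $k=7,11,13$. Hence the terms with $i\geq3$ vanish for $m<3+2\cdot31$.
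\end{proof}

\subsection{A remark on the higher terms}
We have not determined the terms of length at least four in the relations, and we do not know whether a suitable choice of generators removes them. Theorem \ref{main1} thus describes $\n$ explicitly modulo the fourth term of its lower central series. It describes $\n$ itself in degrees below $64$, where $\ff$ has no brackets of length four. The groups $H^i(\n)$ with $3\leq i\leq6$ lie outside the range of Theorem \ref{BMM} and are not computed here.

\end{document}
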